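# Tensor Products Have List Size Independent of the Number of Factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove new upper and lower bounds for list decoding tensor products of codes. Gopalan, Guruswami and Raghavendra showed that tensoring preserves the ratio of list decoding radius to distance. Their list size is doubly exponential in the number $m$ of factors, and they raised the question of making it singly exponential.

- We show that, for *every* code, below the minimum distance the list size has a bound that *does not depend on $m$*, on the alphabet, or on the distance. For linear codes we give a decoder whose running time is a fixed polynomial in the block length, for all $m$.
- If the factors have list size $\ell$ and the radius is a fraction $r<1$ of the distance, our bound is $\exp((\log \ell)^{O(1/(1-r))})$. For general codes this is optimal up to the constant in the exponent. For linear codes, quasipolynomial growth is necessary already with two factors.
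- At and beyond the minimum distance the list size can be exponential in $m$. We prove a matching upper bound for linear codes.

## 1. Introduction

A list decoder must output every codeword within a given distance of a received word. For a code $\mathcal C$ of length $n$, let $\ell(\mathcal C,\eta)$ be the largest number of codewords in a Hamming ball of radius $\eta n$. We study how this quantity behaves under the following operation.

**Definition 1.1.** *(Tensor product)* For codes $\mathcal C_j\subseteq\Sigma^{n_j}$, the code $\mathcal C_1\otimes\cdots\otimes\mathcal C_m$ is the set of $n_1\times\cdots\times n_m$ arrays in which every line in direction $j$ belongs to $\mathcal C_j$.

The factors need not be linear. Throughout, $\delta_j$ is the relative distance of $\mathcal C_j$, $\mathcal T$ is the product, $N=\prod n_j$ and $\Delta=\prod\delta_j$. The relative distance of $\mathcal T$ is at least $\Delta$, with equality for linear codes.

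### 1.1. Prior work and motivation

Gopalan, Guruswami and Raghavendra [GGR] proved that if $\mathcal C_j$ is a $q$-ary code with list size $\ell_j$ at radius $\eta_j$, then

$$\ell\big(\mathcal C_1\otimes\mathcal C_2,\ \min(\delta_1\eta_2,\delta_2\eta_1)-\varepsilon\big)\le q^{O_{\varepsilon,\delta_1,\delta_2}(\log\ell_1\log\ell_2)}. \tag{1.1}$$

They showed that this radius is the right one. By iterating (1.1) they obtained list size $\exp\big(O(\varepsilon^{-2}\log(\ell/\varepsilon))^m\big)$ for $\mathcal C^{\otimes m}$ at radius $\eta\delta^{m-1}-\varepsilon$, and they pointed to $\exp(O(m))$ as a goal. For two binary linear factors they improved (1.1) to a polynomial in $\ell_1\ell_2$.

Hemenway, Ron-Zewi and Wootters [HRW] adapted the method to list recovery and made it local. Kopparty, Resch, Ron-Zewi, Saraf and Silas [KRRSS] derandomized it, and Fathollahi, Ron-Zewi and Wootters [FRW] made the derandomization space-efficient. The list size bounds in this line of work remain at least doubly exponential in $m$. For list recovery of high-rate tensor codes, [KRRSS] show that such growth is unavoidable. For list decoding, we know of no earlier bound at the radius of [GGR] that is better than doubly exponential in $m$.

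### 1.2. Key results in brief

We show that below the minimum distance a list is complicated in only a bounded number of directions. The remaining directions can be merged into a few blocks, each of which behaves like a code of relative distance almost $1$. This removes $m$ from the list size altogether. We then determine, up to a constant factor, how many directions can each contribute a factor $\log\ell$ to the exponent.

**Organization.** Section 2 states the results and Section 3 sets up notation. Section 4 proves the structure theorem for lists, and Section 5 treats two factors. Section 6 proves the main theorem and gives the decoder. Section 7 contains the lower bounds, and Section 8 treats radii beyond the distance.

## 2. Our Results

### 2.1. List decoding below the minimum distance

**Theorem 2.1.** *Let $0<\varepsilon<\rho\le1$, $r=\rho-\varepsilon$ and $\ell\ge3$. If $\ell(\mathcal C_j,\rho\delta_j)\le\ell$ for every $j$, then*

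$$\ell(\mathcal T,r\Delta)\le\exp\Big(K_\varepsilon\,(\ln\ell)^{\min\{m,\ 514/(1-r)\}}\Big),$$

*where $K_\varepsilon=2^{\mathrm{poly}(1/\varepsilon)}$ depends only on $\varepsilon$. For two factors with list sizes $\ell_1,\ell_2$, one also has the bound $\exp\big(O(\varepsilon^{-1}\ln(2\ell_1/\varepsilon)\ln(2\ell_2/\varepsilon))\big)$.*

With $\rho=\eta/\delta$, this is the radius $\eta\delta^{m-1}$ of [GGR]. The slack here is $\varepsilon\Delta$ rather than $\varepsilon$, so the statement stays meaningful as $m\to\infty$.

**Theorem 2.2.** *Suppose in addition that each $\mathcal C_j$ is linear, has a given generator matrix, and can be list decoded to radius $\rho\delta_j$ in time $T$. Then a randomized algorithm list decodes $\mathcal T$ to radius $r\Delta$ using $K'N^{O(1)}T$ steps and field operations. The exponent is absolute, and $K'$ depends only on $\varepsilon$ and $\ell$.*

#### 2.1.1. Implications for natural codes

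Let $J(\delta)=1-\sqrt{1-\delta}$. By the Johnson bounds [Gur], Reed–Solomon codes have list size $O(\varepsilon^{-2})$ at radius $(1-\varepsilon)J(\delta)$, and Hadamard codes have list size $O(\varepsilon^{-2})$ at radius $(1-\varepsilon)\delta$. We decode the former by [GS] and the latter by brute force.

**Corollary 2.3.** *The $m$-wise tensor of a Reed–Solomon code can be list decoded to radius $(1-\varepsilon)\delta^{m-1}J(\delta)$, and that of a $q$-ary Hadamard code to radius $(1-\varepsilon)(1-1/q)^m$. In both cases the list size depends only on $\varepsilon$, and the time is $O_\varepsilon(1)\,\mathrm{poly}(N,\log q)$.*

#### 2.1.2. Proof overview

Call a direction wild for a codeword in the list if the codeword, together with two reference codewords, occupies noticeably more than the minimum possible number of slices in that direction. We prove two facts.

First, each codeword has few wild directions. This is in the spirit of the Kasami–Tokura description of Reed–Muller words of weight below twice the minimum [KT]. Second, many codewords that are wild in different directions cannot all be close to one received word. A comparable anti-concentration step, for low-degree polynomials on the Boolean cube, appears in [ABPSS].

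These facts reduce the problem to $\mathrm{poly}(1/\varepsilon)$ factors. We then remove the factors one at a time, and show that a step which costs a factor $\log\ell$ also lowers the radius by $\Omega((1-r)^2)$.

### 2.2. Lower bounds

In view of the binary case, one might hope for a bound polynomial in $\ell$. This is false, even for linear codes.

**Theorem 2.4.** *For each $m\ge2$ there are $\rho$ and $\varepsilon$, and a family of codes $\mathcal C$ over a fixed alphabet with $\ell(\mathcal C,\rho\delta)\le\ell$ and $\ell\to\infty$, such that*

$$\ell(\mathcal C^{\otimes m},r\delta^m)\ge\exp\big(\Omega_m((\ln\ell)^m)\big),\qquad r=\rho-\varepsilon.$$

*One can arrange either of the following:*

*(a) $\varepsilon$ and $1-r$ are both $\Theta(1/m)$;*

*(b) the codes are linear, and $\varepsilon$ and $1-r$ are both $\Theta(1/m^3)$.*

Thus both terms of the minimum in Theorem 2.1 are needed for general codes, up to the constant $514$. Part (b) with $m=2$ shows that (1.1) is tight for linear codes. For linear codes and unbounded $m$, our results place the best exponent of $\ln\ell$ between $\Omega((1-r)^{-1/3})$ and $O((1-r)^{-1})$. We have not closed this gap.

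### 2.3. Beyond the minimum distance

Theorem 2.1 cannot extend to $r=1$. For example, the $m$-wise tensor of $\{000,011,101,110\}$ has at least $3^m$ words of minimum weight. This kind of growth is the worst possible.

**Theorem 2.5.** *Let $\mathcal C$ be a linear code over $\mathbb F_q$ of relative distance $\delta$, and let $\ell(\mathcal C,\eta)\le\ell$ for some $0<\eta<1$. For every $\varepsilon>0$,*

$$\ell(\mathcal C^{\otimes m},(\eta-\varepsilon)\delta^{m-1})\le A^m,$$

*where $A$ depends only on $q,\delta,\eta,\ell,\varepsilon$.*

This answers the question of [GGR] for all radii.

## 3. Normalized Distances

Give each point of $[n_j]$ measure $1/(\delta_jn_j)$. A *block* is a set $A\subseteq[m]$. Let $\Omega_A=\prod_{j\in A}[n_j]$, with the product measure $\nu$. The space $\Omega_\emptyset$ is one point of measure $1$. All integrals are with respect to $\nu$.

Let $D(X,Y)$ be the set where the arrays $X$ and $Y$ differ. Except in Section 7, their *distance* means $\nu(D(X,Y))$. In these units the radius $r\Delta$ becomes $r$.

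We write $R$ for the received word and $e(X)$ for the distance from $X$ to $R$. Fixing $u\in\Omega_A$ gives a *slice* $X_u$, whose distance from $R_u$ is denoted $e_u(X)$. Thus $e(X)=\int e_u(X)\,du$. A *$J$-line* is a slice whose free coordinates are those in $J$.

For $S\subseteq\Omega_B$ and $A\subseteq B$, let $S_A$ be the projection of $S$ to $\Omega_A$, and let $S[u]$ be the fibre of $S$ over $u\in\Omega_A$. Call $S$ *thick* if every axis-parallel line that meets $S$ does so in measure at least $1$.

**Fact 3.1.** *For codewords $X,Y$, the set $D(X,Y)$ is thick. Unions, projections and fibres of thick sets are thick. Projecting a thick set does not increase its measure, and a nonempty thick set has measure at least $1$.*

The first two sentences follow from the definitions, and the third follows by removing one coordinate at a time. In particular, the product over any block has distance at least $1$ and can be treated as a single factor.

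We will use the following form of the Johnson bound.

**Lemma 3.2.** *Let $0<\varepsilon\le1$, $\tau\le\varepsilon^2/16$ and $\nu(P)\le1+\tau$. Consider a set of words, any two of which differ on a subset of $P$ of measure at least $1-\tau$. Fewer than $2/\varepsilon$ of them lie within distance $1-\varepsilon$ of any given word.*

*Proof.* Add to $P$ a point on which all words agree, so that $\nu(P)=1+\tau$. The sets where the close words agree with the given word have measure at least $\varepsilon$ in $P$, and their pairwise intersections have measure at most $2\tau$. Any $s=\lceil2/\varepsilon\rceil\le3/\varepsilon$ of them would cover measure at least $s\varepsilon-s^2\tau\ge23/16>\nu(P)$. ∎

## 4. The Structure of a List

The goal of this section is the following theorem. It makes no list-decodability assumption on the factors.

**Theorem 4.1.** *Let $0<\varepsilon,\tau\le1$. Let $\mathcal L$ be a set of at least two codewords within distance $1-\varepsilon$ of $R$, and let $Y\in\mathcal L$. Then $[m]$ can be partitioned into $\mathrm{poly}(1/(\varepsilon\tau))$ blocks with the following property. For each block $J$ with $|J|\ge2$ there is a set $P_J\subseteq\Omega_J$ such that*

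$$\nu(P_J)\le1+\tau\qquad\text{and}\qquad\nu\big(D(X,Y)_J\setminus P_J\big)\le\tau\quad\text{for all }X\in\mathcal L.$$

### 4.1. One codeword is wild in few directions

**Lemma 4.2.** *Let $S\subseteq\Omega_B$ be thick, and let $P\subseteq\Omega_B$ satisfy $\nu(S\setminus P)\le1-\varepsilon$. For disjoint blocks $J_1,\dots,J_t\subseteq B$,*

$$\sum_s\nu(S_{J_s}\setminus P_{J_s})\le1/\varepsilon.$$

*Proof.* Let $J=J_s$ and $J'=B\setminus J$. Over each point of $S_{J'}\setminus P_{J'}$ lies a fibre of $S$ that has measure at least $1$ and misses $P$. Hence $\nu(S_{J'}\setminus P_{J'})\le1-\varepsilon$.

For $v\in S_J$, the fibre $S[v]\subseteq S_{J'}$ has measure at least $1$. It therefore meets $P_{J'}$ in measure at least $\varepsilon$. It follows that

$$O_s=\{z\in S:\ z_J\notin P_J,\ z_{J'}\in P_{J'}\}$$

has measure at least $\varepsilon\,\nu(S_J\setminus P_J)$. A point of $O_s$ has $z_{J_i}\in P_{J_i}$ for every $i\ne s$. So the sets $O_s$ are disjoint subsets of $S\setminus P$, and the lemma follows. ∎

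**Lemma 4.3.** *Let $0<\varepsilon,\kappa\le1$. Consider three codewords, not all equal, with pairwise distances at most $2-2\varepsilon$. Let $E$ be the set where they do not all agree. Among any $15/(\varepsilon\kappa^2)$ or more disjoint blocks, some block $J$ has $\nu(E_J)\le1+\kappa$.*

*Proof.* Every point of $E$ lies in at least two of the three difference sets. Hence any two of these sets cover $E$, and $\nu(E)\le3$.

Form $\lceil4/\kappa\rceil$ groups of $h=\lceil2/(\varepsilon\kappa)\rceil$ blocks each. As we add the groups one at a time, the measure of the projection of $E$ grows from $1$ to at most $3$. So for some group, with union $W$ and with $A$ the union of the earlier groups,

$$\nu(E_{A\cup W})-\nu(E_A)\le\kappa/2.$$

Since $\nu(E_A)\ge1$, there is $u\in E_A$ for which the thick set $P=E_{A\cup W}[u]$ has measure at most $1+\kappa/2$.

Two of the three pairs of codewords differ on the slice $u$. Let $S$ and $S'$ be their difference sets. The set $P\cap S_W$ contains the nonempty thick set $S_{A\cup W}[u]$, so $\nu(S_W\setminus P)\le1-2\varepsilon$. The same holds for $S'$.

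Apply Lemma 4.2 to $S_W$ and to $S'_W$, and use $E=S\cup S'$. Summing over the $h$ blocks of the group gives $\sum_J\nu(E_J\setminus P_J)\le1/\varepsilon$. Some block therefore has $\nu(E_J\setminus P_J)\le\kappa/2$. For this block, $\nu(E_J)\le\nu(P)+\kappa/2\le1+\kappa$. ∎

### 4.2. Codewords that are wild in different directions

**Lemma 4.4.** *Let $J_1,\dots,J_t$ be disjoint blocks, let $\kappa=t^{-3}$, and let $P_s\subseteq\Omega_{J_s}$ satisfy $\nu(P_s)\le1+\kappa$. Suppose the codewords $Y,X^1,\dots,X^t$ satisfy*

$$D(X^i,Y)_{J_s}\subseteq P_s\quad(i\ne s),\qquad D(X^s,Y)_{J_s}\not\subseteq P_s.$$

*Then for every $R$ we have $\sum_se(X^s)\ge t-2\beta$, where $\beta=4+\sqrt{2t\ln t}$.*

*Proof.* We may assume $t\ge2\beta$. Each $P_s$ contains a nonempty thick set, so $\nu(P_s)\ge1$. Pick $v_s\in D(X^s,Y)_{J_s}\setminus P_s$.

Let $w$ range over the coordinates outside $J_1\cup\dots\cup J_t$. Let $I(w)$ be the set of $s$ for which $X^s\ne Y$ on the slice $(v_s,w)$. By Fact 3.1, $\int|I(w)|\,dw\ge t$. It is therefore enough to prove, for every $w$, that

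$$\sum_se_w(X^s)\ge(1-2\beta/t)\,|I(w)|. \tag{4.1}$$

Fix $w$, put $I=I(w)$, and work inside the slice $w$. For $s\in I$ and $i\ne s$, the words $X^s$ and $X^i$ differ on this slice, so $e_w(X^s)+e_w(X^i)\ge1$. If $|I|\le t/2$, matching $I$ into its complement proves (4.1). Assume then that $|I|>t/2$. It suffices to show that $\sum_{s\in I}e_w(X^s)\ge|I|-\beta$. Codeword indices now range over $I$.

*Counting errors.* Let $\Pi=\prod_{j=1}^tP_j$, and let $z$ be uniform in $\Pi$. Define

$$\theta_s(z)=\nu\{v\notin P_s:\ X^s\ne Y\text{ at }(v,z_{-s})\},\qquad\theta=\sum_{s\in I}\mathbb E\,\theta_s(z).$$

At a point counted by $\theta_s$, the word $X^s$ differs from all the others, so some word makes an error there. These points lie outside $\Pi$ and are distinct for distinct $s$. They contribute at least $\theta$ to the total error.

Let $\mu(z)$ be the largest multiplicity of a symbol among the $X^s(z)$. The points of $\Pi$ contribute at least $|I|-\mathbb E\mu$ to the total error. It remains to prove that $\mathbb E\mu\le\theta+\beta$.

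*Passing to hybrids.* Let $Q_{is}(z)$ be the indicator of $X^i(z)=X^s(z)$. Then $\mu\le1+\max_i\sum_{s>i}Q_{is}$. Take an independent copy $z'$ of $z$, and put $z^{(s)}=(z_1,\dots,z_s,z'_{s+1},\dots,z'_t)$.

If $j\notin\{i,s\}$, then on any $J_j$-line the words $X^i$ and $X^s$ coincide outside $P_j$. So on that line they are either equal, or agree on measure at most $\kappa$ inside $P_j$. Resampling coordinate $j$ thus changes $Q_{is}$ with probability at most $2\kappa$. For $i<s$ we get $\Pr[Q_{is}(z)\ne Q_{is}(z^{(s)})]\le2\kappa t$. Summing over pairs,

$$\mathbb E\mu\le2+\mathbb E\max_i\sum_{s>i}Q_{is}(z^{(s)}).$$

*The martingale.* Condition on $z'$ and on $z_1,\dots,z_{s-1}$. This fixes the $J_s$-line through $z^{(s)}$, and hence fixes $\theta_s=\theta_s(z^{(s)})$. If $\theta_s>0$, then $X^i$ and $X^s$ are distinct on this line, and they differ on measure exactly $\theta_s$ outside $P_s$. They therefore agree on measure at most $\theta_s+\kappa$ inside $P_s$. So for every $i<s$, the conditional expectation of $Q_{is}(z^{(s)})$ is at most

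$$\pi_s=\theta_s+\kappa+\mathbf 1[\theta_s=0].$$

In the slice $v_s$, the set where $X^s\ne Y$ has measure at least $1$ and lies in $\prod_{j\ne s}P_j$. Hence $\Pr[\theta_s=0]\le1-(1+\kappa)^{-t}\le\kappa t$, which gives $\mathbb E\sum_s\pi_s\le\theta+2$.

For each $i$, subtracting the conditional expectations from $\sum_{s>i}Q_{is}(z^{(s)})$ leaves a sum of at most $t$ martingale differences in $[-1,1]$. Such a sum $Z$ satisfies $\mathbb E e^{xZ}\le e^{x^2t/2}$. The maximum of at most $t$ such sums therefore has expectation at most $\sqrt{2t\ln t}$. Altogether, $\mathbb E\mu\le\theta+\beta$. ∎

### 4.3. Proof of Theorem 4.1

Fix $Y'\in\mathcal L\setminus\{Y\}$. Let $E(X)$ be the set where $X,Y,Y'$ do not all agree. Call a block $J$ *wild* if $\nu(E(X)_J)>1+\tau$ for some $X\in\mathcal L$. If $J$ is not wild, then $P_J=D(Y,Y')_J$ has the required properties, because it has measure at least $1$ and is contained in every $E(X)_J$.

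Choose $t=O(\varepsilon^{-3})$ so that $2\beta<\varepsilon t$ in Lemma 4.4. Put $\kappa=\min(\tau,t^{-3})/t$ and $b=15/(\varepsilon\kappa^2)$. We claim that there are fewer than $t(2b+1)$ disjoint wild blocks.

Suppose not, and choose a witness $X^s$ for each wild block $J_s$. Draw an arc $i\to s$ when $i\ne s$ and $\nu(E(X^i)_{J_s})>1+\kappa$. By Lemma 4.3 all out-degrees are below $b$, so there is an independent set of size $t$. Keep only these indices and put

$$P_s=\bigcup_{i\ne s}E(X^i)_{J_s}.$$

Each set in this union has measure at most $1+\kappa$ and contains $D(Y,Y')_{J_s}$, which has measure at least $1$. So $\nu(P_s)\le1+t\kappa=1+\min(\tau,t^{-3})$.

Since $X^s$ is a witness, $E(X^s)_{J_s}$ contains a point outside $P_s$. On that slice $Y=Y'$, and so $X^s\ne Y$. Lemma 4.4 now shows that the average of the $e(X^s)$ exceeds $1-\varepsilon$. This contradiction proves the claim.

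Finally, scan $[m]$ from the left. Repeatedly remove the shortest wild initial interval, and split it into its last element and the rest. The rest is empty or not wild, and so is whatever remains at the end. This produces at most $2t(2b+1)+1$ blocks. ∎

## 5. Two Factors

In this section codewords are matrices, with rows $X_u$ and columns $X_w$. The idea of eliminating candidate columns with sampled rows is from [GGR]. The idea of using list entries rather than symbols as advice is from [HRW]. What we add is that the bounds do not depend on the relative distances, which in our application can be exponentially small in $m$.

**Definition 5.1.** Let $0<\sigma\le1/2$. For each row $u$, let $\mathcal A_u$ be a set of at most $\ell_1$ row codewords within distance $1-\sigma$ of $R_u$. For each column $w$, let $\mathcal B_w$ be a set of at most $\ell_2$ column codewords within distance $1-\sigma$ of $R_w$. Row $u$ is *good* for $X$ if $X_u\in\mathcal A_u$, and *bad* otherwise; columns are classified likewise. A nonempty family $\mathcal F$ of codewords is *covered* if every $X\in\mathcal F$ has $e(X)\le1$, bad rows of measure at most $1-\sigma$, and bad columns of measure at most $1-\sigma$.

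Suppose $e(X)\le r\le1-2\sigma$. By Markov's inequality, the rows with error above $r+\sigma$ have measure at most $r/(r+\sigma)\le1-\sigma$, and the same holds for columns. So lists of radius $r+\sigma$ cover any family of radius $r$.

If $e_w(X)<\sigma$, then $\mathcal B_w\subseteq\{X_w\}$. Consequently, for every $X\in\mathcal F$,

$$\int|\mathcal B_w\setminus\{X_w\}|\,dw\le\ell_2/\sigma,\qquad\int\sum_{c\in\mathcal B_w}\nu(D(c,R_w))\,dw\le\ell_2/\sigma. \tag{5.1}$$

**Lemma 5.2.** *If $\mathcal F$ is covered, there is a set $U_0$ of rows with $1\le\nu(U_0)\le4\ell_2/\sigma^2$ such that, for $u\notin U_0$, all members of $\mathcal F$ have the same row $a_u$.*

*Proof.* Let $\omega(u)=\int|\{c\in\mathcal B_w:c(u)\ne R(u,w)\}|\,dw$. Put $u$ in $U_0$ if $\omega(u)\ge\sigma/2$, or if no row codeword is at distance less than $\sigma/2$ from $R_u$. By (5.1) and Markov's inequality, these rows have measure at most $2\ell_2/\sigma^2+2/\sigma$. Add rows if necessary to reach measure $1$.

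For $u\notin U_0$, let $a_u$ be the codeword nearest to $R_u$. If some $X\in\mathcal F$ had $X_u\ne a_u$, these two rows would differ on good columns of measure at least $\sigma$. Then $X_u$ and $R_u$ would differ on good columns of measure more than $\sigma/2$, contradicting $\omega(u)<\sigma/2$. ∎

**Lemma 5.3.** *Let $\mathcal F$ be covered and let $M\ge1$. Let $\mathcal B'_w$ be sets of column codewords such that $\int|\mathcal B'_w\setminus\{X_w\}|\,dw\le M$ for all $X\in\mathcal F$. Then there is $\mathcal F'\subseteq\mathcal F$ with*

$$\ln\big(|\mathcal F|/|\mathcal F'|\big)=O\big(\sigma^{-1}\ln(M/\sigma)\ln(\ell_1\ell_2M/\sigma)\big)$$

*such that $\nu\{w:X'_w\in\mathcal B'_w\setminus\{X_w\}\}<\sigma/4$ for all $X,X'\in\mathcal F'$.*

*Proof.* Delete from $\mathcal B'_w$ every word that disagrees with one of the rows $a_u$, $u\notin U_0$. No member of $\mathcal F$ uses such a word. Put $t=\sigma^{-1}\ln(16M/\sigma)$, and draw $s=\lceil t\,\nu(U_0)\rceil$ independent uniform rows from $U_0$.

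Fix $X\in\mathcal F$. Say that $c\in\mathcal B'_w\setminus\{X_w\}$ *survives* if it agrees with $X_w$ on every sampled row that is good for $X$. The words $c$ and $X_w$ differ on good rows in $U_0$ of measure at least $\sigma$. So $c$ survives with probability at most $e^{-\sigma t}=\sigma/(16M)$. By Markov's inequality,

$$\Pr\big[\text{the columns with a survivor have measure less than }\sigma/4\big]\ge3/4. \tag{5.2}$$

Fix a reference word $Y\in\mathcal F$. The rows where $X$ differs from $Y$ have measure at most $2$, so the expected number of samples among them is at most $4t$. With probability at least $3/4$ there are at most $16t$ such samples.

Choose a sample for which both events hold for at least half of the $X\in\mathcal F$. For each such $X$, record the positions in the sample where $X_u\ne Y_u$. At each of them, record $X_u$ if the row is good, and $\perp$ otherwise. There are at most $(1+s(\ell_1+1))^{16t}$ possible records, and $s=O(t\ell_2/\sigma^2)$.

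Let $\mathcal F'$ consist of the words with the most common record. If $X,X'\in\mathcal F'$, they agree on all sampled rows that are good for $X$. So any $X'_w\in\mathcal B'_w\setminus\{X_w\}$ is a survivor for $X$. ∎

**Corollary 5.4.** *A covered family satisfies $\ln|\mathcal F|=O\big(\sigma^{-1}\ln(\ell_1/\sigma)\ln(\ell_2/\sigma)\big)$.*

*Proof.* By symmetry assume $\ell_2\le\ell_1$. Apply Lemma 5.3 with $\mathcal B'_w=\mathcal B_w$ and $M=\ell_2/\sigma$, as (5.1) permits. Two members of $\mathcal F'$ differ on columns of measure less than $(1-\sigma)+\sigma/4<1$, so they are equal. ∎

Taking $\sigma=\varepsilon/2$ gives the two-factor bound in Theorem 2.1.

## 6. Analysis of Many Factors

### 6.1. Removing one factor

Fix $\bar r<1$ and $\lambda\ge1$. Consider a product of $k$ factors, each of distance at least $1$. Call a family of codewords *narrow* if, on every line along every factor, its members take at most $e^\lambda$ distinct values within distance $\bar r$ of $R$. This property passes to subfamilies and to slices.

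Let $G_k(r)$ be the supremum of $1+\ln|\mathcal F|$ over all such products, all $R$, and all narrow families $\mathcal F$ within distance $r$ of $R$. Then $G_k(r)=1$ for $r<1/2$, and $G_1(r)\le2\lambda$ for $r\le\bar r$.

**Lemma 6.1.** *Let $k\ge2$, $1/2\le r\le\bar r-\sigma$, and $0<\sigma\le\gamma=(1-r)^2/512$. Then*

$$G_k(r)\le\sigma^{-O(1)}\max\{\lambda\,G_{k-1}(r-\gamma),\ G_{k-1}(r+\sigma)\}.$$

*Proof.* View the lines along the first factor as columns, and the complementary slices as rows. Let $\mathcal B_w$ consist of the columns of members of $\mathcal F$ that lie within $r+\sigma$ of $R_w$. Then $\ln|\mathcal B_w|\le\lambda$. The rows of members that lie within $r'$ of $R_u$ form a narrow family, so the logarithm of their number is at most $G_{k-1}(r')$.

Put $F_X=\{u:e_u(X)>r-\gamma\}$, and split $\mathcal F$ into two parts.

*Words with $\nu(F_X)\le1-\gamma$.* These are covered using row lists of radius $r-\gamma$. By Corollary 5.4, the logarithm of their number is at most $\sigma^{-O(1)}\lambda\,G_{k-1}(r-\gamma)$.

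*Words with $\nu(F_X)>1-\gamma$.* Here $\nu(F_X)\le r/(r-\gamma)\le1+4\gamma$. The total error outside $F_X$ is at most $r-(1-\gamma)(r-\gamma)\le2\gamma$. Therefore $H_X=\{u:e_u(X)\ge1/2\}$ has measure at most $1+8\gamma$.

These words are covered using row lists of radius $r+\sigma$. Apply Lemma 5.3 with rows and columns exchanged. As the auxiliary set for row $u$, take the codewords at distance less than $1/2$ from $R_u$; there is at most one. It can differ from $X_u$ only when $u\in H_X$, so we may take $M=2$. At a cost of $\sigma^{-O(1)}(\lambda+G_{k-1}(r+\sigma))$ in the logarithm of the size, we obtain a subfamily $\mathcal F'$ in which

$$\nu(H_X\setminus H_{X'})<\sigma/4\qquad\text{for all }X,X'\in\mathcal F'.$$

Fix $Y\in\mathcal F'$ and put $P=H_Y$. Two members $X,X'$ agree on all rows outside $H_X\cup H_{X'}$. Hence any two distinct values that $\mathcal F'$ takes on a column differ on measure at least $1-\sigma/2$ inside $P$.

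Apply Lemma 3.2 with $\tau=8\gamma$ and with $(1-r)/2$ in place of $\varepsilon$. It shows that on each column $\mathcal F'$ takes fewer than $4/(1-r)\le1/\sigma$ values within $r+\sigma$ of $R$. With these shorter column lists, Corollary 5.4 gives $\ln|\mathcal F'|\le\sigma^{-O(1)}G_{k-1}(r+\sigma)$. Adding the bounds proves the lemma. ∎

### 6.2. Proof of Theorem 2.1

Let $\mathcal L$ be the list at radius $r\le1-\varepsilon$, and assume $|\mathcal L|\ge2$. Apply Theorem 4.1 with $\tau=\varepsilon^2/128$. This gives $k\le\min\{m,\mathrm{poly}(1/\varepsilon)\}$ blocks, which we regard as the factors. Put $\bar r=r+\varepsilon/2$ and $\lambda=\ln\max(\ell,4/\varepsilon)$.

The family $\mathcal L$ is narrow. For a singleton block this is the hypothesis of the theorem. For a larger block $J$, two distinct values of $\mathcal L$ on a $J$-line differ on measure at least $1-2\tau$ inside $P_J$, so Lemma 3.2 applies with $\varepsilon/2$ and $2\tau$.

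Set $\sigma=\varepsilon^2/(2048k)$. Apply Lemma 6.1 repeatedly, until one factor remains or the radius falls below $1/2$. The current radius $x$ never exceeds $r+(k-1)\sigma\le\bar r\le1-\varepsilon/2$, so the hypotheses of the lemma hold at every step.

Track the quantity $1/(1-x)$, which is always at least $1$. A step that costs a factor $\lambda$ replaces $x$ by $x-(1-x)^2/512$, and so lowers this quantity by at least $1/513$. Any other step raises it by at most $4\sigma/\varepsilon^2\le1/k$. There are at most $k-1$ steps, and hence at most $513/(1-r)$ steps of the first kind. The base case contributes at most $2\lambda$. Thus

$$\ln|\mathcal L|\le2\sigma^{-O(k)}\lambda^{\min\{k,\ 514/(1-r)\}}.$$

Since $\lambda\le\ln(4/\varepsilon)\ln\ell$, the theorem follows. ∎

### 6.3. An efficient decoder

We now prove Theorem 2.2. We may assume $m\ge2$ and all $n_j\ge2$, so that $N\ge2^m$.

Split the factors according to a balanced binary tree of depth $h=\lceil\log_2m\rceil$, and let $\sigma=\varepsilon/(2h)$. A node at depth $i$ decodes to radius $r+i\sigma\le\rho-\varepsilon/2$. By Theorem 2.1, every list in the recursion has size at most some $L=L(\varepsilon,\ell)$. The leaves use the given decoders. An internal node runs the procedure below. Its Steps 4 and 5 are the last two phases of the decoder of [GGR].

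> **Algorithm 1.**
>
> 1. Recursively decode all rows and columns, obtaining $\mathcal A_u$ and $\mathcal B_w$.
> 2. Compute $U_0$ and the rows $a_u$ as in Lemma 5.2. If $\nu(U_0)>4L/\sigma^2$, return the empty list. Otherwise prune the sets $\mathcal B_w$ and sample $s$ rows as in Lemma 5.3, with $M=L/\sigma$. Run Steps 3–5 for every labelling of the sampled rows by elements of $\mathcal A_u\cup\{\perp\}$.
> 3. For each column, choose a member of $\mathcal B_w$ consistent with all labels other than $\perp$. Erase the column if there is none.
> 4. For each row, choose a member of $\mathcal A_u$ that disagrees with the unerased columns on measure less than $\sigma/4$. Erase the row if there is none.
> 5. Decode the columns from the erased rows by linear algebra. Keep the result if it is a codeword within the required radius.

Let $X$ be in the list. Consider the labelling that gives $X_u$ to its good rows and $\perp$ to its bad rows. By (5.2), with probability at least $3/4$ the columns chosen wrongly in Step 3 have measure less than $\sigma/4$. Only bad columns are erased, and they have measure at most $1-\sigma$.

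A row codeword other than $X_u$ then disagrees with the chosen columns on measure more than $3\sigma/4$. So Step 4 recovers every good row and accepts no wrong row. The erased rows have measure less than $1$, and Step 5 outputs $X$.

There are at most $2mN$ recursive calls in all. Repeating Steps 2–5 $O(\log(NL))$ times in each call makes all calls correct with probability at least $2/3$. The number of labellings is

$$(L+1)^s=\exp\big(\mathrm{poly}(Lh/\varepsilon)\big)=O_{\varepsilon,\ell}(2^m)=O_{\varepsilon,\ell}(N).$$

This gives the stated running time. ∎

## 7. Lower Bounds

In this section distances are ordinary relative distances. Both constructions apply a fixed function to the values of multilinear forms.

Let $\mathbb K=\mathbb F_Q$. There are $Q^{a^m}-1$ nonzero $m$-linear forms $M$ on $(\mathbb K^a)^m$. Each is nonzero at a random point with probability at least $(1-1/Q)^m$. By scaling one argument, its nonzero values are equally likely. So for any $Z\subseteq\mathbb K^*$,

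$$\Pr_x[M(x)\in Z]\ge\frac{|Z|}{Q}\Big(1-\frac mQ\Big). \tag{7.1}$$

### 7.1. General codes

Take a prime $q\in[8m,16m]$ and let $Q=q^2$. Let $Z=\zeta+\mathbb F_q$, where $\zeta\notin\mathbb F_q$; this is Bose's Sidon set [Bos]. For $\xi\ne0,1$, the sets $Z$ and $\xi Z$ are distinct affine lines over $\mathbb F_q$, so they share at most one point.

Let $\phi$ send all of $Z$ to a new symbol $\star$ and fix the rest of $\mathbb K$. Define

$$\mathcal C=\{y\mapsto\phi(u\cdot y):\ u\in\mathbb K^a\}.$$

For $u\ne u'$, the two words agree at $y$ only if $u\cdot y=u'\cdot y$ or both values lie in $Z$. The first event has probability $1/Q$. The second has probability $(q/Q)^2=1/Q$ when $u,u'$ are linearly independent, and at most $1/Q$ otherwise. Thus $\delta\ge1-2/Q$.

The words $\phi\circ M$ are distinct and lie in $\mathcal C^{\otimes m}$. By (7.1), their distance from the all-$\star$ word is at most

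$$1-\frac3{4q}\le\Big(1-\frac1{2q}\Big)\delta^m.$$

Taking $\rho=1$, $\varepsilon=1/(2q)$, $\ell=Q^a$ and $a\to\infty$ proves Theorem 2.4(a). ∎

The choice $a=2$ also shows that the list size can be doubly exponential in $1/\varepsilon$ when $\ell=\mathrm{poly}(1/\varepsilon)$.

### 7.2. Linear codes

For a linear code we need a polynomial $\psi$ that takes the value $1$ much more often than any nonzero word in the span of the functions $\psi(u\cdot y)$ takes the value $0$. Take a prime $q\in[4m,8m]$, and set

$$Q=q^5,\qquad\psi(z)=z^{q^2+1}-z^q.$$

The next lemma is the period-five property of the Lyness recurrence [Lyn]. Using Frobenius relations to find trinomials that split over small fields is classical; see [MMWRW].

**Lemma 7.1.** *The equation $\psi(z)=1$ has $q^2+1$ solutions in $\mathbb K^*$.*

*Proof.* The roots of $\psi-1$ in the algebraic closure are nonzero. They are simple, since the derivative is $z^{q^2}$. For a root $z$, the conjugates $z_j=z^{q^j}$ are nonzero and satisfy $z_{j+2}z_j=z_{j+1}+1$. Hence

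$$z_2=\frac{z_1+1}{z_0},\qquad z_3=\frac{z_0+z_1+1}{z_0z_1},\qquad z_4=\frac{z_0+1}{z_1},\qquad z_5=z_0.$$

So $z\in\mathbb F_{q^5}$. ∎

Let $\mathcal C$ be the $\mathbb K$-linear code of all functions on $\mathbb K^a$ of the form

$$f=B+G,\qquad B(y)=\sum_{i,j}b_{ij}\,y_iy_j^{q^2},\qquad G(y)=\sum_ic_i\,y_i^q.$$

It contains $\psi(u\cdot y)$ for every $u$.

**Lemma 7.2.** *The relative distance of $\mathcal C$ satisfies $1-(q+1)/Q\le\delta\le1-1/Q$.*

*Proof.* The word $y_1^q$ gives the upper bound.

Suppose $G\ne0$, so that $\Pr[G=0]=1/Q$. We have $\gcd(q^2-q+1,\,q^5-1)=1$, because $q^2-q+1$ divides $q^6-1$ and is coprime to $q-1$. So when $G(y)\ne0$, at most one $\xi\in\mathbb K^*$ satisfies

$$f(\xi y)=\xi^{q^2+1}B(y)+\xi^qG(y)=0.$$

Hence $\Pr[f=0]\le2/Q$.

Suppose instead that $f=B$, and choose $v$ with $B(v)\ne0$. We show that each line parallel to $v$ contains at most $q+1$ zeros (compare [Blu]). If $y$ is one zero, any other has the form $y+v/x$ with $x\in\mathbb K^*$. It satisfies an equation $B(v)+\alpha x+\alpha'x^{q^2}=0$, where $\alpha,\alpha'$ depend only on $y$ and $v$. If $\alpha=\alpha'=0$, there are no solutions. Otherwise the additive map $x\mapsto\alpha x+\alpha'x^{q^2}$ has a kernel of size at most $q$, since $\gcd(q^2-1,q^5-1)=q-1$. So there are at most $q$ solutions. ∎

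The next proof separates codewords by rank, following the deletion argument of Gopalan, Klivans and Zuckerman [GKZ].

**Lemma 7.3.** *We have $\ell(\mathcal C,\,1-3/(2Q))=O_q(Q^{11a})$.*

*Proof.* Suppose the matrix $b$ has rank $h$. Consider the additive character $\chi(z)=\exp(2\pi i\,\mathrm{Tr}(\xi z)/q)$, where $\xi\ne0$. Write $v^{(d)}$ for the entrywise $d$-th power. Then

$$f(y+v)-f(y)=y^{\mathsf T}bv^{(q^2)}+v^{\mathsf T}by^{(q^2)}+f(v).$$

Averaging over $y$ shows that

$$|\mathbb E\,\chi(f)|^2\le\Pr_v\big[\xi bv^{(q^2)}+(\xi b^{\mathsf T}v)^{(q^3)}=0\big].$$

In the variable $x=v^{(q^2)}$, this system reads $Ax^{(q)}=A'x$, where $A$ has rank $h$. Choose an invertible $h\times h$ submatrix of $A$ and fix the other variables. The $q$-th power of each remaining variable is then an affine function of the remaining variables. So the monomials with all exponents below $q$ span the functions on the solution set, and there are at most $q^h$ solutions. Consequently $|\mathbb E\,\chi(f)|^2\le(q/Q)^h=q^{-4h}$, and

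$$\Pr[f=0]\le1/Q+q^{-2h}.$$

Words of rank at least $6$ thus have weight at least $1-1/Q-q^{-12}$. For this distance, the $Q$-ary Johnson radius is at least $1-1/Q-q^{-6}\ge1-5/(4Q)$. By the Johnson bound [Gur], a ball of radius $1-3/(2Q)$ contains only $O_q(1)$ words whose pairwise differences have rank at least $6$.

Take a maximal such set. Every codeword in the ball differs from one of its members by a word of rank at most $5$, and there are at most $Q^{11a}$ such words. ∎

*Proof of Theorem 2.4(b).* Put $\rho=1-1/Q$ and $\varepsilon=1/(2q^3)$. By Lemmas 7.2 and 7.3, $\ell(\mathcal C,\rho\delta)\le\ell=O_q(Q^{11a})$.

The words $\psi\circ M$ lie in $\mathcal C^{\otimes m}$. They are distinct, because the function $\xi\mapsto\psi(\xi z)$ determines $z$. By (7.1) and Lemma 7.1, each is within distance $1-q^2/Q$ of the all-ones word. Since $m\le q/4$,

$$(\rho-\varepsilon)\delta^m\ge1-\frac{1+q^2/2+m(q+1)}{Q}\ge1-\frac{q^2}{Q}.$$

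The list therefore has at least $Q^{a^m}-1=\exp(\Omega_m((\ln\ell)^m))$ members. ∎

## 8. Beyond the Minimum Distance

We return to the units of Section 3. As in [GGR], we use a generalized Hamming weight. A linear code over $\mathbb F_q$ of dimension at least $2$ and distance at least $1$ has support of measure at least $1+1/q$. This follows by averaging the weights in a two-dimensional subcode.

**Lemma 8.1.** *Let $V$ be a linear code of dimension $d\ge1$ and distance at least $1$, and let $i\ge0$ be an integer. A subspace $U\subseteq V^{\otimes m}$ whose support has measure less than $1+i/q$ lies in the span of at most $d^{2i}$ pure tensors of $V^{\otimes m}$.*

*Proof.* We use induction on $m$. The cases $m=0$, $i=0$ and $U=0$ are trivial. Let $V'$ be the span of the lines, in the last direction, of members of $U$.

If $V'$ is spanned by one word $c$, then $U=U'\otimes c$. The support of $U'$ has no larger measure than that of $U$, and we apply induction to $U'$.

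Otherwise, let $U_v$ be the space of slices at position $v$ of the last coordinate. The positions with $U_v\ne0$ have measure at least $1+1/q$, and each such $U_v$ has support of measure at least $1$. Call $v$ *heavy* if the support of $U_v$ has measure at least $1+(i-1)/q$. The heavy positions have measure less than $1$, since otherwise the support of $U$ would have measure at least $1+i/q$.

The remaining positions therefore contain an information set $I$ for $V$, with $|I|=d$. Then $U\subseteq\big(\sum_{v\in I}U_v\big)\otimes V$. By induction, this space lies in the span of $d\cdot d^{2(i-1)}\cdot d$ pure tensors. ∎

*Proof of Theorem 2.5.* Let $\rho=\eta/\delta$. By Theorem 2.1 we may assume $\rho>1$. Implied constants depend on $q,\delta,\eta,\ell,\varepsilon$.

Translate so that $0$ is in the list. Every nonzero $X$ in the list then has support $S$ with $\nu(S)\le2\rho$. Let $V$ be the span of the words of $\mathcal C$ of weight at most $\rho$, so that $\dim V\le\ell$. Let $J_0$ be the set of directions in which some line of $X$ lies outside $V$.

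We first show that $|J_0|=O(1)$. For $j\in J_0$, choose a linear functional that vanishes on $V$ but not on every line of $X$ in direction $j$. Applying it to all these lines gives a nonzero word of $\mathcal C^{\otimes(m-1)}$. So the lines of weight above $\rho$ form a set of measure at least $1$, and they carry at least half of $S$.

Let $z$ be uniform in $S$, and let $W_j(z)\ge1$ be the weight of the line through $z$ in direction $j$. The entropy inequality $\sum_jH(z_j\mid z_{-j})\le H(z)$ reads

$$\sum_j\mathbb E\ln W_j(z)\le\ln\nu(S).$$

Each $j\in J_0$ contributes at least $(\ln\rho)/2$. Hence $|J_0|\le2\ln(2\rho)/\ln\rho$.

Let $J=[m]\setminus J_0$, and let $U\subseteq V^{\otimes J}$ be the span of the $J$-lines of $X$. Its support is $S_J$, which has measure at most $2\rho$. By Lemma 8.1, $U$ lies in the span of $O(1)$ pure tensors. So $|U|=O(1)$, and there are $\exp(O(m))$ possibilities for the pair $(J_0,U)$.

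Fix this pair, so that $X\in\mathcal C^{\otimes J_0}\otimes U$. Restrict $U$ and $R$ to the support of $U$. Then pad both with zero coordinates until the coordinates of $U$ have total measure $\mu\in[2\rho,2\rho+1]$. This increases no distance to $R$. Now $U$ has relative distance at least $1/\mu$, and its list size at relative radius $\rho/\mu$ is at most $|U|=O(1)$.

The bound (1.1) depends only on $q$, the slack, the two list sizes and a lower bound on the relative distances [GGR, Theorem 5.7]. Applying it at most $|J_0|$ times shows that $O(1)$ words of $\mathcal C^{\otimes J_0}\otimes U$ lie within distance $\rho-\varepsilon/\delta$ of $R$. Summing over the pairs $(J_0,U)$ completes the proof. ∎
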